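\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ga}{G^{\mathrm{ad}}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\nr}[1]{\left\|#1\right\|}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ch}{Ch}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title[Heights of modular equations]{Asymptotics for the heights of modular equations and Hecke translates}
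\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Shimura variety, and consider a Hecke correspondence of degree~$d$ on~$X$. We prove an asymptotic formula for the height of the associated modular equations, with an explicit main term of size $d\log d$ and an error $O(d\log\log d)$. This extends Cohen's asymptotic for the classical modular polynomials to all Shimura varieties, including those of exceptional type. We deduce it from a formula for the height of the Hecke translates of an arbitrary subvariety of~$X$, whose main term is given by Schubert calculus.
\end{abstract}

\keywords{Heights, modular equations, Hecke correspondences, Shimura varieties}

\maketitle

\section{Introduction}

Let $\Phi_N$ be the classical modular polynomial of level~$N$, and let $d$ be its degree in each variable. Its \emph{height} $h(\Phi_N)$ is the logarithm of the largest absolute value of its coefficients. Cohen~\cite{Coh} proved that
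\begin{equation}\label{eq:cohen}
 h(\Phi_N)=6d\Bigl(\log N-2\sum_{p\mid N}\frac{\log p}{p}+O(1)\Bigr).
\end{equation}

Every Hecke correspondence on a Shimura variety is described by similar \emph{modular equations}, whose size governs the cost of algorithms for isogenies of abelian varieties. Here we ask what becomes of~\eqref{eq:cohen} for these equations.

To our knowledge, only upper bounds are available in higher dimension. Kieffer bounded the height of a rational fraction in terms of its values~\cite{Kie21}. Combining this with Faltings's isogeny inequality, he obtained a bound $O(d\log l)$ on PEL Shimura varieties, where $l$ is the degree of the isogenies, and suggested that it is optimal~\cite{Kie22}. See also~\cite[Thm.~5.1]{Lik}. For general modular curves of genus zero, Ehrlich and Kieffer~\cite{EK} recently proved an upper bound with the expected leading term. A lower bound has to exclude cancellations between numerators and denominators. On exceptional Shimura varieties, there are moreover no abelian varieties to which Faltings's inequality could be applied.

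\subsection{Modular equations.}
Let $(G,\mathcal D)$ be any Shimura datum, let $K\subset G(\A_f)$ be a compact open subgroup, and let $X$ be the associated Shimura variety, of dimension $n\geq1$. Its canonical bundle extends to an ample $\Q$-line bundle~$\omega$ on the Baily--Borel compactification~$X^*$. Sections of $\omega^w$ are called modular forms of weight~$w$. Each $a\in G(\A_f)$ defines a Hecke correspondence $T_a$ of degree $d(a)=\#(KaK/K)$. We write $a_p$ for the image of~$a$ in $\Ga(\Q_p)$.

The Shimura datum also determines a flag variety $\Fl$ over a number field~$L$. Let $V$ be the representation of $\Ga$ that gives its anticanonical embedding, and fix a basis of~$V$. We put
\[
 \lambda(a)=\sum_p\sum_{v\mid p}\frac{[L_v:\Q_p]}{[L:\Q]}\log\nr{a_p}_{V,v},
 \qquad
 \kappa(a)=\sum_{a_p\notin \Ga(\Z_p)}\frac{\log p}{p}.
\]
As $d(a)\to\infty$, we have $\lambda(a)\asymp\log d(a)$ and $\kappa(a)=O(\log\log d(a))$. For isogenies with kernel $(\Z/N\Z)^g$ between principally polarized abelian varieties of dimension~$g$, we have $\lambda(a)=\frac{g(g+1)}2\log N+O(1)$.

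Let $S$ and $S'$ be connected components of~$X$. Let $j=(j_1,\dots,j_n)$ be a transcendence basis of $\Qb(S)$, and let $f\in\Qb(S')$ be nonconstant. We say that $f$ has \emph{weight}~$w$ if its polar divisor on $S'^*$ is $\Q$-linearly equivalent to $w\omega$. This holds when $f$ is a quotient of two forms of weight~$w$ without common divisor. If $T_a$ maps $S$ to~$S'$, the associated modular equation is
\[
 \Psi_a(J,Y)=\prod_{x\in S,\ j(x)=J}\ \prod_{y\in T_ax}\bigl(Y-f(y)\bigr)\ \in\Qb(J_1,\dots,J_n)[Y].
\]
Its height is the projective height of the coefficients of its numerator and denominator, in lowest terms.

\newcommand{\eqstatement}{Let $S,S',j,f$ be as above, with $f$ of weight~$w$, and write $\delta=[\Qb(S):\Qb(j)]$. For every $a\in G(\A_f)$ such that $T_a$ maps $S$ to~$S'$, we have
\[
 h(\Psi_a)=\delta\,w\,d(a)\bigl(\lambda(a)+O(1+\kappa(a))\bigr).
\]
The implied constant is independent of~$a$.}

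\begin{thm}\label{thm:eq}\eqstatement\end{thm}

No condition is imposed on $a$ at the primes of bad reduction. By~\eqref{eq:cohen}, the term $\kappa(a)$ cannot be dropped. Here are two special cases.

\begin{cor}\label{cor:eq}
Let $\ell$ be a prime.
\begin{enumerate}
\item The Siegel modular equation of level $\ell$ for abelian surfaces, attached to $f=I_4I_6'/I_{10}$ and written in Igusa invariants, has height $10\ell^3\log\ell+O(\ell^3)$.
\item Let $f$ be a Hauptmodul on a congruence modular curve of genus zero and of degree $m$ over $X(1)$. If $\ell$ is prime to the level and the Hecke correspondence of level $\ell$ preserves the curve, then its modular equation has height $\frac6m\ell\log\ell+O(\ell)$.
\end{enumerate}
\end{cor}

In the second case, \cite{EK} gives the upper bound $\frac6m\ell\log\ell+O(\ell\sqrt{\log\ell})$.

\subsection{Subvarieties.}
Specializing $Y$ in $\Psi_a$ gives an equation for a Hecke translate of a divisor. We determine the height of $T_aZ$ for subvarieties $Z$ of every dimension. The Chern numbers of automorphic bundles on $Z$ define a cycle class on~$\Fl$. This class is a combination of Schubert varieties, and we let $\chi(Z)$ be the corresponding combination of the weights of their Chow forms. Replacing $V$ by other representations, one defines $\lambda_\chi(a)$ for any rational weight~$\chi$. See \S\ref{sec:heights} for both definitions.

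\newcommand{\mainstatement}{For every irreducible subvariety $Z$ of $X_{\Qb}$ and every $a\in G(\A_f)$, we have
\[
 \frac{h(T_aZ)}{d(a)}=h(Z)+\lambda_{\chi(Z)}(a)
 +\deg(Z)\cdot O\Bigl(\kappa(a)+\log\Bigl(2+\frac{h(Z)}{\deg Z}\Bigr)\Bigr).
\]
Heights and degrees are taken with respect to~$\omega$, and the implied constant is independent of $Z$ and~$a$.}

\begin{thm}\label{thm:main}\mainstatement\end{thm}

For a point, the term $\lambda_{\chi(Z)}(a)$ is $\lambda(a)$. On a Hilbert modular variety, for $Z$ of dimension $e$ and cyclic isogenies of level~$\mathfrak n$, it is
\[
 \frac{(e+1)(n-e)}{n}\deg(Z)\log N(\mathfrak n).
\]
Taking for $Z$ the diagonal in $X\times X$ gives the height of the Hecke correspondence itself, which Autissier~\cite{Aut03} computed for the modular curve. The proof also yields the following result on the stable Faltings height~$h_F$.

\begin{cor}\label{cor:faltings}
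Let $A$ be a principally polarized abelian variety of dimension $g$ over~$\Qb$. The average of $h_F(A/C)$, over the maximal isotropic subgroups $C\simeq(\Z/N\Z)^g$ of $A[N]$, is
\[
 h_F(A)+\frac g2\log N+O_g\Bigl(1+\sum_{p\mid N}\frac{\log p}{p}\Bigr).
\]
\end{cor}

Thus Faltings's inequality $h_F(A/C)\leq h_F(A)+\frac g2\log N$ is nearly an equality on average, whatever the reduction of~$A$. Such averages were studied in~\cite{Sil,Aut03} for elliptic curves, and in~\cite{Aut05} in higher dimension.

Our proof is local. At a finite place, we use the metric on $\omega$ given by Scholze's Hodge--Tate period map~\cite{Sch}. Metrics of this kind were used to define heights by Pila, Shankar and Tsimerman~\cite{PST}, following Kato and Koshikawa. The change of height then becomes a function on $\Ga(\Q_p)$, which we extend to a subharmonic function on $\Ga(\Qb_p)$. Intersection theory on $\Fl$ gives its generic value. We recover its average over Hecke translates by a version of the interpolation bounds in~\cite[\S3]{Kie21}.

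It would be interesting to identify a second term as in~\eqref{eq:cohen}; we do not do so here.

\subsection*{Organization of the paper.}
Section~\ref{sec:heights} contains the definitions. In Section~\ref{sec:HT}, we state the results from $p$-adic Hodge theory that we use and construct the metrics. Sections~\ref{sec:finite} and~\ref{sec:arch} treat the finite and the archimedean places. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:eq} in Section~\ref{sec:eq}.

\section{Heights on Shimura varieties}\label{sec:heights}

We take $L$ Galois over~$\Q$, containing the reflex field and splitting~$\Ga$. We also assume that the components of $X$ and all our fixed choices are defined over~$L$. For a place $v$ of~$L$, let $n_v=[L_v:\Q_v]/[L:\Q]$, and let $\abs{\cdot}_v$ extend the usual absolute value of~$\Q_v$. Unless otherwise indicated, constants are independent of $a$, $Z$ and~$v$.

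\subsection{Metrics and energies.}
We write metrics on $\omega$ additively, so that a form $s$ of weight $w$ has norm $\abs{s}e^{-w\psi}$ for the metric~$\psi$. Embed $X^*$ in a projective space by modular forms. Let $\psi_v$ be the metric on $\omega$ induced by the maximum norm if $v$ is finite, and by the euclidean norm otherwise. The degree and height of a subvariety $Z\subset X$ of dimension $e$ are the geometric and arithmetic intersection numbers $\omega^e$ and $\overline\omega^{\,e+1}$ on its closure~\cite{BGS,Zha}. We have $h(Z)\geq0$. Another embedding changes finitely many $\psi_v$ by bounded amounts, and changes $h(Z)$ by $O(\deg Z)$.

For two continuous semipositive metrics $\psi,\psi'$ at~$v$, the \emph{energy} is
\[
 \En_Z(\psi,\psi')=\sum_{i=0}^e\int_Z(\psi-\psi')\,c_1(\psi)^ic_1(\psi')^{e-i}.
\]
Replacing $\psi'$ by $\psi$ increases the height by $n_v\En_Z(\psi,\psi')$. If the metrics are only defined on a generically finite cover $Z'$ of~$Z$, we compute the energy on $Z'$ and divide by the degree $[Z':Z]$. The energy is a cocycle in $(\psi,\psi')$. It is nondecreasing and concave in~$\psi$, and we have (see~\cite{BE})
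\begin{align}
 \abs{\En_Z(\psi,\psi')}&\leq(e+1)\deg(Z)\sup\abs{\psi-\psi'},\label{eq:lip}\\
 \En_Z(\psi,\psi')&\leq(e+1)\int_Z(\psi-\psi')\,c_1(\psi')^e.\label{eq:concave}
\end{align}

\subsection{Hecke translates.}
For an open subgroup $U\subset K$, let $X_U$ be the Shimura variety of level~$U$. If $\gamma^{-1}U\gamma\subset K$, right translation by $\gamma$ gives a finite map $p_\gamma\colon X_U^*\to X^*$ over~$L$, whose differential identifies $p_\gamma^*\omega$ with~$\omega$. Choose compatible irreducible subvarieties $Z_U\subset X_U$ above~$Z$. For $U$ small enough,
\[
 T_aZ=\frac1{[Z_U:Z]}\sum_{\gamma\in KaK/K}(p_\gamma)_*Z_U.
\]
This cycle has degree $d(a)\deg Z$. By the projection formula,
\begin{equation}\label{eq:local}
 \frac{h(T_aZ)}{d(a)}-h(Z)=\sum_v n_v\,\En_v(Z,a),
\end{equation}
where
\[
 \En_v(Z,a)=\int_K\En_Z(p_{ka}^*\psi_v,\psi_v)\,dk
\]
and $dk$ has mass one. If $Z$ is not defined over~$L$, the right hand side of~\eqref{eq:local} is to be averaged over the conjugates of $Z$ over~$L$.

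\subsection{The weight of a subvariety.}
Let $M\subset\Ga$ be the centralizer of the Hodge cocharacter. Let $P$ be the parabolic subgroup with Levi $M$ that is opposite to the stabilizer of the Hodge filtration, and let $\Fl=\Ga/P$. A representation $W$ of $M$ defines a homogeneous bundle $W_\Fl$ on~$\Fl$. For $U$ neat, it also defines an automorphic bundle $W_X$ on~$X_U$, which we extend canonically to a smooth projective toroidal compactification $X_U^\tor$~\cite{Mum}. The tangent bundle of $\Fl$ corresponds to $\Omega^1(\log)$. Hence the anticanonical bundle $\OO(1)$ of $\Fl$ corresponds to~$\omega$. It embeds $\Fl$ in the space of lines of $V=H^0(\Fl,\OO(1))^\vee$.

Fix a maximal torus and a Borel subgroup $\mathsf T\subset B\subset P$. Let $\chi_0$ be the highest weight of~$V$, and write $\chi\mapsto\chi^*$ for the opposition involution on weights. The Chow form $\Ch(\Sigma)$ of a Schubert variety $\Sigma\subset\Fl$ of dimension~$e$ is an element of $(\mathrm{Sym}^{\deg\Sigma}V)^{\otimes(e+1)}$. It is an eigenvector for~$B$, so its weight $\chi_\Sigma$ is dominant.

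The Schubert varieties form a basis of the Chow group of~$\Fl$. Write each element $\Sigma^\vee$ of the dual basis as a rational polynomial in Chern classes of bundles~$W_\Fl$. Let $\Sigma^\vee_X$ be the same polynomial in the Chern classes of the~$W_X$.

\begin{defn}
Let $Z\subset X$ be irreducible of dimension~$e$, and let $\overline Z_U$ be the closure of $Z_U$ in $X_U^\tor$. We put
\[
 \deg_\Sigma(Z)=\frac{\Sigma_X^\vee\cdot\overline Z_U}{[Z_U:Z]},
 \qquad
 \chi(Z)=\sum_{\dim\Sigma=e}\deg_\Sigma(Z)\,\chi_\Sigma,
\]
and extend these definitions linearly to cycles.
\end{defn}

These quantities are invariant under conjugation over~$L$. Equality~\eqref{eq:class} below shows that they are independent of the choices, and that $0\leq\deg_\Sigma(Z)\leq\deg Z$.

\subsection{The size of a Hecke operator.}
Fix a Chevalley model of $\Ga$ over the integers of~$L$, with the induced models of $\Fl$ and~$V$, and models of the bundles $W_\Fl$ used above. We call $p$ \emph{good} if it exceeds a constant, which we will enlarge finitely many times. For good~$p$, the model comes from a reductive group over~$\Z_p$, and $K$ has the hyperspecial factor $G(\Z_p)$.

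For every~$p$, the Cartan decomposition gives $a_p=k_1tk_2$. Here $t$ lies in the positive chamber of a fixed maximal $\Q_p$-split torus. The elements $k_1,k_2$ lie in a fixed compact set, which is $\Ga(\Z_p)$ if $p$ is good. For $v\mid p$, conjugate $t$ to an element $t_v\in\mathsf T(\overline{L_v})$ with $\abs{\alpha(t_v)}_v\geq1$ for all positive roots~$\alpha$. We define
\[
 \lambda_\chi(a)=\sum_{v\nmid\infty}n_v\langle\chi,t_v\rangle,
 \qquad\text{where }\langle\chi,t_v\rangle=\log\abs{\chi(t_v)}_v
\]
is extended linearly to rational weights. If $\chi$ is dominant, $\langle\chi,t_v\rangle$ is the logarithm of the norm of $a_p$ in the representation of highest weight~$\chi$, up to a bounded error that vanishes for almost all~$v$. Thus $\lambda(a)=\lambda_{\chi_0}(a)+O(1)$, and from now on we take $\lambda=\lambda_{\chi_0}$.

\begin{lem}\label{lem:lambda}
For fixed~$\chi$, the numbers $\lambda_\chi(a)$, $\lambda_{\chi^*}(a)$ and $\lambda_\chi(a^{-1})$ differ by $O(1)$. Moreover $1+\lambda(a)\asymp1+\log d(a)$ and $\kappa(a)=O(\log(2+\lambda(a)))$.
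\end{lem}

\begin{proof}
We may assume that $\chi$ is dominant. Dualizing the representation gives $\lambda_\chi(a^{-1})=\lambda_{\chi^*}(a)+O(1)$. Conjugating it by $\mathrm{Gal}(L/\Q)$ only permutes the places above each~$p$, so this changes $\lambda_\chi(a)$ by $O(1)$. Complex conjugation sends $\chi$ to~$\chi^*$, because $\Ga_\R$ is an inner form of a compact group. This proves the first claim.

The Galois average of $\chi_0$ is dominant, and is nonzero on every geometric simple factor of~$\Ga$. Hence it involves every simple root with a positive coefficient, and $1+\lambda(a)\asymp1+\log\prod_p\nr{\mathrm{Ad}\,a_p}$. Up to constants, $d(a)=[K:K\cap aKa^{-1}]$ lies between this product and a fixed power of it: use a root subgroup for the lower bound, and a principal congruence subgroup for the upper bound. Finally, each good prime occurring in $\kappa(a)$ divides the product, and \cite[Lem.~6.2]{Kie21} applies.
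\end{proof}

\section{Hodge--Tate metrics}\label{sec:HT}

Fix a place $v\mid p$. Let $\Qb_p$ be an algebraic closure of~$L_v$, with ring of integers $O$ and completion~$\C_p$, and fix a generator of $\Z_p(1)$. The following theorem is due in this generality to Rodr\'iguez Camargo~\cite[Thm.~4.2.1]{RC} and Boxer--Pilloni~\cite[\S4.4]{BP}. It rests on~\cite{DLLZ}.

\begin{thm}\label{thm:HT}
On the pro-Kummer-\'etale cover of $X_U^\tor$ of infinite level at~$p$, there is a morphism $\pi$ to~$\Fl$, together with tensor-compatible isomorphisms
\begin{equation}\label{eq:HT}
 W_X\otimes\widehat\OO\simeq\pi^*W_\Fl
\end{equation}
over~$\C_p$. Away from the boundary, we have $\pi(x\gamma)=\gamma_p^{-1}\pi(x)$ for $\gamma\in G(\A_f)$, and the isomorphisms~\eqref{eq:HT} are equivariant.
\end{thm}

The homogeneous coordinates on $\Fl$ thus pull back to a column $u$ of sections of $\omega\otimes\widehat\OO$. For $g\in\Ga(\Qb_p)$, acting on~$V$, we define a metric on $\omega$ by
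\[
 \phi_g=\log\nr{gu}.
\]
It is well defined on $X_U(\Qb_p)$ for small~$U$, and only depends on the coset $\Ga(O)g$. By equivariance,
\begin{equation}\label{eq:equiv}
 p_\gamma^*\phi_1=\phi_{\gamma_p^{-1}}.
\end{equation}
The map $\pi$ is not algebraic, but its reductions are.

\begin{lem}\label{lem:approx}
Let $Z\subset X_{\Qb_p}$ be irreducible, let $g_0\in\Ga(\Qb_p)$, and let $m\geq1$. Fix finitely many representations $W$ of~$M$. For $U$ small enough, there exist a finite cover $Z'$ of $\overline Z_U$ and a flat projective model $\ZZ$ of $Z'$ over the integers of a finite extension of~$L_v$, with the following properties.
\begin{enumerate}
\item The formal completion of $\ZZ$ is covered by open sets $\ZZ_\alpha$ with morphisms $\pi_\alpha\colon\ZZ_\alpha\to\Fl$. Modulo~$p^m$, these agree on overlaps, and agree with $g_0\pi$ at points above $Z_U(\Qb_p)$.
\item Each $W_X$ extends to a vector bundle on~$\ZZ$, with isomorphisms to $\pi_\alpha^*W_\Fl$ on the~$\ZZ_\alpha$. Modulo~$p^m$, these agree on overlaps, and agree with the translate of~\eqref{eq:HT} by~$g_0$ at the same points.
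\end{enumerate}
The induced map $\overline\pi\colon\ZZ_s\to\Fl_s$ on special fibers satisfies
\begin{equation}\label{eq:class}
 \overline\pi_*[\ZZ_s]=[Z':Z]\sum_\Sigma\deg_\Sigma(Z)\,[\Sigma].
\end{equation}
\end{lem}

\begin{proof}
Take $U$ so small that $g_0U_pg_0^{-1}$ is trivial modulo~$p^m$, and adjoin the $p^m$-th roots of unity to~$L_v$. Modulo~$p^m$, the values of $g_0\pi$ and of the translate of~\eqref{eq:HT} at a point then only depend on its image in~$X_U$.

Cover the model of $\Fl$ by affine spaces on which the $W_\Fl$ are trivial. Locally on the pro-Kummer-\'etale site, our data consist of finitely many sections of~$\widehat\OO$, namely the coordinates of $g_0\pi$ and those of a basis of each~$W_X$. Locally again, they can be approximated to any precision by sections of the uncompleted sheaf~$\OO$, which are defined at a finite stage. By quasi-compactness, we obtain a Kummer \'etale covering of $X_U^\tor$ by finitely many affinoids. They carry maps to $\Fl$ and bases of the~$W_X$ that are congruent to the exact ones modulo~$p^m$.

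We claim that this covering admits local sections, for the analytic topology, over some finite cover $Z'$ of~$\overline Z_U$. Adjoining roots of local equations of the boundary reduces us to an \'etale covering. At a point $z$ of the adic space, it splits over a finite Galois extension of the completed residue field. The algebraic residue field is dense in the completed one. By Krasner's lemma, the extension is therefore the splitting field of a polynomial with coefficients in the algebraic local ring at~$z$. Normalize the variety in a splitting field of this polynomial. The covering then has a section at every point above~$z$, hence on a neighborhood of each such point. Finite maps are closed, so finitely many points $z$ suffice, and we take the compositum.

By Raynaud's theorem, the resulting finite open covering of $Z'$ comes from an open covering of the formal completion of a projective model~$\ZZ$. We may take $\ZZ$ normal, so that congruences at all $\Qb_p$-points are congruences of functions. This gives~(1). For the same reason, the transition matrices between our bases are integral, and congruent to those of~$W_\Fl$. They define formal vector bundles, which are algebraic by Grothendieck's existence theorem. This gives~(2).

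We may include among the $W$ all the representations that occur in the classes~$\Sigma^\vee$. Since $\ZZ$ is flat, the Chern numbers of its two fibers agree. Hence $\Sigma^\vee\cdot\overline\pi_*[\ZZ_s]=\Sigma_X^\vee\cdot Z'$, which is~\eqref{eq:class}.
\end{proof}

From now on we enlarge the base field of $\ZZ$ freely. We write $\LL$ for the model of $\omega$ on~$\ZZ$, and $u_\alpha$ for the column of sections of $\LL$ given by~$\pi_\alpha$.

\begin{lem}\label{lem:nef}
Each $\phi_g$ extends to a semipositive model metric on a finite cover of~$\overline Z_U$.
\end{lem}

\begin{proof}
Let $b$ be a scalar multiple of the matrix of $g$ on~$V$, and let $r\geq1$, chosen so that $b$ and $p^rb^{-1}$ are integral. Apply Lemma~\ref{lem:approx} with $g_0=1$ and $m>2r$. The coordinates of $bu_\alpha$ generate $\mathcal J\LL$, where $\mathcal J$ is an ideal containing~$p^r$. Since $u_\alpha\equiv u_\beta$ modulo~$p^m$, this ideal is independent of~$\alpha$. Similarly, $\nr{bu_\alpha}=\nr{bu}$ at every point.

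Let $D$ be the exceptional divisor of the blow-up of~$\mathcal J$. Then $\LL(-D)$ defines the metric $\phi_g$, up to a constant. It is generated by the coordinates of $bu_\alpha$, which glue modulo~$p$ as sections of $\LL(-D)$. It is therefore globally generated on the special fiber.
\end{proof}

To compare $\phi_1$ with $\psi_v$ uniformly in~$v$, we need two further known results. Let $X_0$ be a Shimura variety for $\Ga$ of neat level. Spread out $X_0$, its compactifications, and the filtered de Rham bundle $\mathcal M$ of the adjoint representation. For almost all~$v$, the following holds.
\begin{enumerate}
\item[(a)] The adjoint $\Z_p$-local system $\mathbb L$ is log crystalline in the sense of Faltings, after a Tate twist that puts its weights in $[0,2]$. The de Rham comparison isomorphism identifies the filtered bundle underlying its Fontaine--Laffaille module with~$\mathcal M$. See~\cite[Thms.~2.9 and~7.1]{PST}, the appendix there by Esnault and Groechenig, and~\cite[\S5]{BST}.
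\item[(b)] All prime-to-$p$ Hecke correspondences extend to finite \'etale correspondences on the smooth model of~$X_0$~\cite[\S\S5--6]{BST}.
\end{enumerate}
The rigidity argument behind~(a) applies in real rank at least two. The other cases follow by pulling back from $\mathrm{Res}_{F/\Q}\,\Ga_F$, for a suitable real quadratic field~$F$.

\begin{prop}\label{prop:compare}
We have $\abs{\psi_v-\phi_1}=O(\log p/p)$ at all $\Qb_p$-points of the tower~$(X_U)$. If $p$ is good, then $p_\gamma^*\psi_v=\psi_v$ for every $\gamma$ with $\gamma_p\in\Ga(\Z_p)$.
\end{prop}

\begin{proof}
For each~$v$, the difference $\psi_v-\phi_1$ is bounded. Indeed, it is bounded on lifts of the components of $X$ by Lemma~\ref{lem:nef}, and $K$ changes $\phi_1$ by bounded amounts. We may therefore discard finitely many places and work on~$X_0$. We may also assume that $\psi_v$ is the metric of the integral model of $\Omega^n(\log)$, that $\gr^2\mathcal M=\Omega^1(\log)$, and that the Killing form is perfect on $\mathbb L$ and on~$\mathcal M$.

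A point $x\in X_0(\Qb_p)$ extends to an integral point of the toroidal model. By the definition of Faltings's functor, (a) gives a filtered map $\mathcal M\otimes A_{\mathrm{cris}}\to\mathbb L\otimes A_{\mathrm{cris}}$ at~$x$. On graded pieces, it induces the isomorphisms~\eqref{eq:HT} between $\gr^i\mathcal M_x\otimes\C_p$ and the $i$-th graded piece of the Hodge--Tate filtration of $\mathbb L_x\otimes\C_p$.

For $i\leq2<p$, the module $\gr^iA_{\mathrm{cris}}$ is generated by $(t/(\zeta_p-1))^i$, where $t$ is Fontaine's element. So the $i$-th isomorphism has norm at most $p^{i/(p-1)}$. By the Killing form, its inverse is the transpose of the isomorphism of index $2-i$. Taking determinants for $i=2$, we obtain
\[
 \abs{\psi_v-\phi_1}\leq\frac{2n\log p}{p-1}.
\]

For the second claim, let $q_1,q_2$ be the two projections of a prime-to-$p$ correspondence, and let $s$ be one of the forms defining~$\psi_v$. By~(b), the coefficients of the characteristic polynomial of $q_2^*s$ along $q_1$ are modular forms that are integral on the model of~$X_0$. For almost all~$v$, this model is fiberwise dense in the normal model of~$X_0^*$, so they are integral there too. Hence $q_2^*s$ has norm at most one for $q_1^*\psi_v$. This shows that $q_2^*\psi_v\leq q_1^*\psi_v$, and we conclude by symmetry.
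\end{proof}

\section{Energies from their values at integers}\label{sec:finite}

We keep the place $v\mid p$, and fix an irreducible $Z\subset X_{\Qb_p}$ of dimension $e$ with its lifts~$Z_U$. By Lemma~\ref{lem:nef}, we can define
\[
 \En(g)=\En_Z(\phi_g,\phi_1)\qquad\text{for }g\in\Ga(\Qb_p).
\]
This function is left invariant under $\Ga(O)$, hence locally constant. By~\eqref{eq:concave},
\begin{equation}\label{eq:growth}
 \En(gg_0)\leq\En(g_0)+(e+1)\deg(Z)\log\nr g.
\end{equation}

We call a function $F\colon\Qb_p\to\R$ \emph{subharmonic} if on every disc it is a finite sum
\begin{equation}\label{eq:riesz}
 F(x)=c+\sum_i\nu_i\log\max\{\abs{x-x_i},r_i\},\qquad\nu_i\geq0,\ r_i>0.
\end{equation}
A polynomial is controlled $p$-adically by its values at integers~\cite[Thm.~3.4]{Kie21}. The same is true of these functions.

\begin{lem}\label{lem:interp}
Let $F\colon\Qb_p^{\,r}\to\R$ be locally constant and subharmonic in each variable. Assume that $F(x)-\Delta\log^+\nr x$ is bounded above, where $\Delta\geq0$. If $R\geq1$ and $\nr x\leq R$, then
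\[
 F(x)\leq\int_{\Z_p^r}F+r\Delta\Bigl(\log R+\frac{\log p}{p-1}\Bigr).
\]
\end{lem}

\begin{proof}
Treating one variable at a time, we may assume that $r=1$. Write $F$ as in~\eqref{eq:riesz} on a disc of radius greater than~$R$. The terms with $\max\{\abs{x_i},r_i\}>R$ are constant on the disc of radius~$R$. The supremum of $F$ on the disc of radius $R'$ is a convex function of $\log R'$, and its right slope at $R$ is the total mass of the other terms. This mass is therefore at most~$\Delta$. In each of these terms, the logarithm is at most $\log R$ at~$x$, and its integral is at least $\int_{\Z_p}\log\abs y\,dy=-\log p/(p-1)$.
\end{proof}

In the next two proofs, $\langle\cdot\rangle$ denotes the $(e+1)$-fold Deligne self-pairing of a line bundle, for a flat projective morphism of relative dimension~$e$. It commutes with base change, and its degree on a complete curve is the top self-intersection number above that curve~\cite[Ch.~4]{YZ}.

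\begin{lem}\label{lem:psh}
For every morphism $g\colon\A^1\to\Ga$ over~$\Qb_p$, the function $x\mapsto\En(g(x))$ is subharmonic.
\end{lem}

\begin{proof}
After an affine change of variable, it suffices to consider the unit disc. Let $b(x)$ be a constant multiple of the matrix of $g(x)$ such that $b(x)$ and $p^rb(x)^{-1}$ have entries in $O[x]$. We repeat the proof of Lemma~\ref{lem:nef} on $\ZZ\times\A^1$. This gives a blow-up $\mathcal W$ and a line bundle $\LL(-D)$ that is globally generated on the special fiber. Above each $x\in O$, it defines $\phi_{g(x)}$, up to a constant independent of~$x$.

By the Raynaud--Gruson theorem, the strict transform of $\mathcal W$ is flat over a normalized blow-up $\mathcal B$ of $\A^1$ centered in the special fiber. The line bundle $\langle\LL(-D)\rangle\otimes\langle\LL\rangle^{-1}$ on $\mathcal B$ is trivialized on the generic fiber, so it defines a vertical divisor. By base change, the associated model function on the unit disc is $\En(g(x))$, up to a constant.

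The bundle $\langle\LL\rangle$ is trivial, and $\langle\LL(-D)\rangle$ has nonnegative degree on every exceptional curve of~$\mathcal B$. Hence the Laplacian of this model function is nonnegative away from the Gauss point. This is the meaning of~\eqref{eq:riesz}, the discs $(x_i,r_i)$ corresponding to the exceptional curves.
\end{proof}

\begin{lem}\label{lem:generic}
Let $g_0\in\Ga(\Qb_p)$, and let $t\in\mathsf T(\Qb_p)$ satisfy $\abs{\alpha(t)}\geq1$ for all positive roots~$\alpha$. For every $g\in\Ga(O)$ whose reduction lies in a certain dense open set, we have
\begin{equation}\label{eq:generic}
 \En(tgg_0)=\En(g_0)+\langle\chi(Z),t\rangle.
\end{equation}
Moreover, $\En(tg_0)\leq\En(g_0)+\langle\chi(Z),t\rangle$.
\end{lem}

\begin{proof}
Choose $b$ and $r$ for $t$ as in Lemma~\ref{lem:nef}, and apply Lemma~\ref{lem:approx} to $g_0$ with $m>2r$. Let $\mathcal G$ be the integral model of~$\Ga$. On the model of~$\Fl$, the linear forms given by the rows of $b$ define an ideal $\mathcal I$ containing~$p^r$. Let $D_0$ be the exceptional divisor of its blow-up. Let $\xi$ be the cycle class of codimension $e$ on $\Fl_s$ obtained by pushing forward
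\[
 \sum_{i=0}^ec_1\bigl(\OO(1)\bigr)^i\,c_1\bigl(\OO(1)(-D_0)\bigr)^{e-i}\cap[D_0].
\]

Consider the formal morphisms $\varphi_\alpha\colon\mathcal G\times\ZZ_\alpha\to\Fl$ given by $(g,z)\mapsto g\pi_\alpha(z)$. They are flat, because $\mathcal G\times\ZZ_\alpha\to\Fl\times\ZZ_\alpha$ is smooth and $\ZZ$ is flat. They glue to a morphism $\varphi$ modulo~$p^m$, and they pull $\mathcal I$ back to the same ideal~$\mathcal J$. By flatness, they induce isomorphisms
\[
 \varphi^*\bigoplus_i\mathcal I^i/\mathcal I^{i+1}\simeq\bigoplus_i\mathcal J^i/\mathcal J^{i+1}.
\]
These are determined in degree one, and $p^m\in\mathcal J^2$, so they glue as well. Let $\mathcal W$ be the blow-up of $\mathcal G\times\ZZ$ along~$\mathcal J$. We have shown that its exceptional divisor~$D$, with the restrictions of $\LL$ and $\LL(-D)$, is the flat pullback of $D_0$ by~$\varphi$. Therefore, above the generic point $\eta$ of $\mathcal G_s$,
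\[
 \sum_{i=0}^e\LL^i\cdot\LL(-D)^{e-i}\cdot D_\eta=\deg(\varphi^*\xi)_\eta=\xi\cdot\overline\pi_*[\ZZ_s].
\]

The local ring of $\mathcal G$ at $\eta$ is a discrete valuation ring. So $\mathcal W$ is flat over it, and hence over an open neighborhood $\mathcal U$ of~$\eta$. On~$\mathcal U$, the bundle $\langle\LL\rangle\otimes\langle\LL(-D)\rangle^{-1}$ defines a multiple of the special fiber, whose multiplicity we have just computed. Pulling back by $g\in\mathcal U(O)$, and accounting for the scalar in~$b$, we find
\begin{equation}\label{eq:linear}
 [Z':Z]\bigl(\En(tgg_0)-\En(g_0)\bigr)=\Lambda\bigl(\overline\pi_*[\ZZ_s]\bigr),
\end{equation}
where $\Lambda$ is a linear form on the Chow group of $\Fl$ that only depends on~$t$.

To compute~$\Lambda$, we apply the same argument to the model of a Schubert variety~$\Sigma$, with its inclusion in~$\Fl$. Local heights are logarithms of norms of Chow forms~\cite[\S4.3]{BGS}. If $\Ch(\Sigma)$ is scaled to have norm one, we thus get $\Lambda([\Sigma])=\log\nr{tg\Ch(\Sigma)}$ for generic $g\in\Ga(O)$. The vector $g\Ch(\Sigma)$ is integral, and its weights are at most~$\chi_\Sigma$. Its component of weight $\chi_\Sigma$ has norm one when $g$ reduces to the open Bruhat cell $B^-B$. Hence $\Lambda([\Sigma])=\langle\chi_\Sigma,t\rangle$, and~\eqref{eq:generic} follows from~\eqref{eq:class} and~\eqref{eq:linear}.

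Finally, $\Ga(\overline{\mathbb F}_p)$ is generated by root subgroups. So there exists $g(x)\in\Ga(O[x])$ with $g(0)=1$ and $g(1)\in\mathcal U(O)$. The subharmonic function $\En(tg(x)g_0)$ takes the value~\eqref{eq:generic} on all but finitely many residue classes of~$O$. By~\eqref{eq:riesz}, this value is its maximum on~$O$, and we take $x=0$.
\end{proof}

\begin{prop}\label{prop:finite}
Let $t_v$ be the element of $\mathsf T(\Qb_p)$ attached to~$a_p^{-1}$ by the Cartan decomposition. Then
\[
 \En_v(Z,a)=\langle\chi(Z),t_v\rangle+O\Bigl(\deg(Z)\frac{\log p}p\Bigr).
\]
If $p$ is good and $a_p\in\Ga(\Z_p)$, then $\En_v(Z,a)=\langle\chi(Z),t_v\rangle=0$.
\end{prop}

\begin{proof}
The last claim follows from Proposition~\ref{prop:compare}. By the same proposition, together with~\eqref{eq:lip} and~\eqref{eq:equiv}, we may replace $\En_v(Z,a)$ by $\int_K\En(a_p^{-1}k_p)\,dk$.

There are finitely many bad places, so errors $O(\deg Z)$ are allowed at these places. We may therefore conjugate the integral structure over~$O$ there. We then arrange, at every place, that $\mathsf T$ contains the chosen split torus and that $B$ lies in the corresponding minimal parabolic $\Q_p$-subgroup. Let $\mathsf N$ be the unipotent radical of this parabolic subgroup, and $\mathsf P^-$ the opposite parabolic subgroup. Write $a_p^{-1}=k_1tk_2$, so that $t=t_v$. By~\eqref{eq:growth}, we may drop~$k_1$, and neglect $\En(k_2k_p)$.

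Choose a lattice $\mathfrak n\simeq\Z_p^r$ in $\mathrm{Lie}\,\mathsf N$ such that $k_2^{-1}\exp(\mathfrak n)k_2$ lies in the image of~$K$, for every $k_2$ in our compact set. Choose $R\geq1$ such that $\mathsf N(O)\subset\{\exp x:\nr x\leq R\}$. For good~$p$, we can take $\mathfrak n=\mathrm{Lie}\,\mathsf N(\Z_p)$ and $R=1$, since the image of $G(\Z_p)$ is normal in $\Ga(\Z_p)$ and contains $\mathsf N(\Z_p)$. For $g_0=k_2k_p$, put
\[
 F(x)=\En\bigl(t\exp(x)g_0\bigr)-\En(g_0)-\langle\chi(Z),t\rangle.
\]
By the invariance of~$dk$, it is enough to show that $\int_{\Z_p^r}F=O(\deg(Z)\log p/p)$, uniformly in~$g_0$.

The inequality in Lemma~\ref{lem:generic}, applied to $\exp(x)g_0$, and~\eqref{eq:growth} give
\[
 F(x)\leq(e+1)\deg(Z)\log\nr{\exp x}.
\]
This proves the upper bound. The matrix $\exp x$ is a polynomial in $x$ of degree less than $\dim V$. So $F$ satisfies the hypotheses of Lemma~\ref{lem:interp} with $\Delta=O(\deg Z)$, by Lemma~\ref{lem:psh}.

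The cell $\mathsf P^-\mathsf N$ is open, so~\eqref{eq:generic} holds for some $g=q\exp(x_0)$ with $q\in\mathsf P^-(O)$ and $\nr{x_0}\leq R$. Since $tqt^{-1}\in\Ga(O)$, this says that $F(x_0)=0$. Lemma~\ref{lem:interp} now gives
\[
 \int_{\Z_p^r}F\geq-r\Delta\Bigl(\log R+\frac{\log p}{p-1}\Bigr).\qedhere
\]
\end{proof}

\section{Energies at archimedean places}\label{sec:arch}

Let $v$ be archimedean. By~\cite{Kaz}, the components of $X_U\otimes_{L,v}\C$ are again arithmetic quotients of hermitian symmetric domains. The K\"ahler--Einstein volume form defines the Petersson metric $\psi^{\mathrm{Pet}}$ on~$\omega$. It has positive curvature and is invariant under all the~$p_\gamma$. Setting $\rho=\psi_v-\psi^{\mathrm{Pet}}$, we have
\begin{equation}\label{eq:rho}
 p_\gamma^*\psi_v-\psi_v=p_\gamma^*\rho-\rho.
\end{equation}
If $X$ is compact, this is bounded and $\En_v(Z,a)=O(\deg Z)$.

Otherwise, choose forms $s_i$ over $L$ of the same weight $w_1$ whose common zero locus is the boundary of~$X^*$. Let $\beta$ be the function $w_1^{-1}\log\max_i\nr{s_i}$, shifted by a constant so that $\beta\leq-2$. It is $\theta$-plurisubharmonic ($\theta$-psh), where $\theta=c_1(\psi_v)$. By~\cite{Mum}, we have $\rho=O(\log\abs\beta)$, and $\rho$ is integrable for the invariant measure.

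\begin{lem}\label{lem:arch}
The function $\rho$ is bounded below. The function $\int_K(p_{ka}^*\psi_v-\psi_v)\,dk$ is bounded above on~$X^*$, uniformly in~$a$.
\end{lem}

\begin{proof}
Fix a small ball in each component of~$X$. By the compactness of normalized $\theta$-psh functions, the supremum of such a function on a component of $X^*$ exceeds its supremum on the ball by $O(1)$.

For $0<\varepsilon\leq1$, the function $(\varepsilon\beta-\rho)/2$ is $\theta$-psh on $X$ and tends to $-\infty$ at the boundary. It is therefore $\theta$-psh on~$X^*$, and bounded above independently of~$\varepsilon$. Letting $\varepsilon\to0$ proves the first claim.

The second function is $\theta$-psh on~$X^*$. Normalized Hecke operators do not increase $L^1$ norms, so by~\eqref{eq:rho} its $L^1$ norm is at most $2\nr\rho_{L^1}$. The submean inequality bounds it above on the balls, hence everywhere.
\end{proof}

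\begin{prop}\label{prop:arch}
Let $Z\subset X_\C$ be irreducible of dimension~$e$, and put $H=\deg(Z)^{-1}\int_Z\abs\beta\,\theta^e$. Then, for some constant~$C$,
\[
 -C\deg(Z)\log H\leq\En_v(Z,a)\leq C\deg(Z).
\]
\end{prop}

\begin{proof}
The upper bound follows from~\eqref{eq:concave} and Lemma~\ref{lem:arch}. For the lower bound, fix $\gamma\in KaK$. By~\eqref{eq:rho} and Lemma~\ref{lem:arch}, we have $p_\gamma^*\psi_v-\psi_v\geq-A\log_2\abs\beta$ for a constant $A$ independent of~$\gamma$. This difference is also bounded, by a constant depending on~$\gamma$. Put $\beta_i=\max\{\beta,-2^i\}$ and
\[
 \tau=A\sum_{i=i_0}^{i_1}2^{-i}\beta_i.
\]
Each $i\leq\log_2\abs\beta$ contributes $-A$ to~$\tau$. So, for any $i_0\geq1$ and all large enough~$i_1$, we have $p_\gamma^*\psi_v\geq\psi_v+\tau-Ai_0$.

Let $\varepsilon_i=A2^{-2i/3}$. Choose $i_0=O(\log H)$ such that $2^{i_0}\geq H$, $\varepsilon_{i_0}\leq1$ and $\sum_{i\geq i_0}2^{-i/3}\leq1$. The metric $\psi_v+\varepsilon_i\beta_i$ has curvature $(1-\varepsilon_i)\theta+\varepsilon_ic_1(\psi_v+\beta_i)$. Each measure in its energy is thus at most $\theta^e$ plus a positive measure of mass at most $e\varepsilon_i\deg Z$. Consequently,
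\[
 \En_Z(\psi_v+\varepsilon_i\beta_i,\psi_v)\geq-(e+1)\deg(Z)\bigl(\varepsilon_iH+e\varepsilon_i^22^i\bigr).
\]
Now $\tau=\sum_i2^{-i/3}\varepsilon_i\beta_i$ is a convex combination of $0$ and the $\varepsilon_i\beta_i$. By concavity,
\[
 \En_Z(\psi_v+\tau,\psi_v)\geq-(e+1)\deg(Z)\sum_{i\geq i_0}\bigl(AH2^{-i}+eA^22^{-2i/3}\bigr).
\]
The sum is bounded, and we conclude by the monotonicity of the energy.
\end{proof}

\section{Heights of Hecke translates}\label{sec:main}

We can now add up the local estimates and prove Theorem~\ref{thm:main}, which we state again.

\begin{thm}\mainstatement\end{thm}

\begin{proof}
By Proposition~\ref{prop:finite}, the finite places contribute
\[
 \lambda_{\chi(Z)}(a^{-1})+O\bigl(\deg(Z)(1+\kappa(a))\bigr)
\]
to~\eqref{eq:local}. Since $0\leq\deg_\Sigma(Z)\leq\deg Z$, Lemma~\ref{lem:lambda} allows us to replace $a^{-1}$ by~$a$. This concludes the proof if $X$ is compact.

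Otherwise, one of the forms $s_i$ of Section~\ref{sec:arch} does not vanish on~$Z$. The induction formula for heights gives
\[
 0\leq h(Z\cdot\dv s_i)=w_1h(Z)+\sum_vn_v\int_Z\log\nr{s_i}_v\,c_1(\psi_v)^e,
\]
where we average over the conjugates of~$Z$. The norms $\nr{s_i}_v$ are bounded, by $1$ for almost all~$v$. So the average of~$H$ over the archimedean places and the conjugates of~$Z$ is $O(1+h(Z)/\deg Z)$. We conclude by Proposition~\ref{prop:arch} and the concavity of the logarithm.
\end{proof}

\begin{lem}\label{lem:divisor}
If $Z$ is a point, then $\chi(Z)=\chi_0$. If $Z$ is the divisor of a modular form on a component of~$X^*$ and has no component in the boundary, then $\chi(Z)=\deg(Z)\chi_0^*$.
\end{lem}

\begin{proof}
The first claim is immediate. For the second, we may assume that the level is neat. The pullback of $Z$ to $X^\tor$ is its strict transform plus divisors $D$ whose images in $X^*$ have dimension at most $n-2$. These satisfy $\omega^{n-1}\cdot D=0$.

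Write $\omega=\sum\omega_i$ according to the irreducible factors of~$\Fl$. Each $\omega_i$ is the determinant of the smallest Hodge subbundle of a polarized variation of Hodge structure, so it is nef~\cite{Kaw}. Hence all monomials of degree $n-1$ in the $\omega_i$ vanish on~$D$. The factors of $\Fl$ have Picard rank one, so the classes $\Sigma^\vee$ of codimension $n-1$ can be written in terms of these monomials. We may thus ignore the divisors~$D$. By Hirzebruch--Mumford proportionality~\cite{Mum}, the class $\sum\deg_\Sigma(Z)[\Sigma]$ is then $\deg(Z)/\deg(\Fl)$ times the hyperplane class.

The hyperplane section given by a highest weight vector $l\in V^\vee$ is $B$-stable, so it is a sum of Schubert divisors. Its Chow form is obtained by substituting $l$ in one argument of the invariant form $\Ch(\Fl)$. It therefore has weight $\deg(\Fl)\chi_0^*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faltings}]
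On the Siegel variety, $\omega$ is the $(g+1)$-th power of the Hodge bundle. By~\cite[Ch.~V]{FC}, $(g+1)h_F$ differs by $O(1)$ from the height defined by $\psi_v$ at finite places and by $\psi^{\mathrm{Pet}}$ at infinity. For this height, \eqref{eq:local} has no archimedean term. Take $a=\mathrm{diag}(N\cdot1_g,1_g)$. The weight $\chi_0$ is the sum of the $g(g+1)/2$ roots in the unipotent radical of the Siegel parabolic subgroup, and each of them takes the value $N$ on~$a$. We apply Proposition~\ref{prop:finite} and Lemma~\ref{lem:lambda}.
\end{proof}

\section{Heights of modular equations}\label{sec:eq}

We return to the setting of Theorem~\ref{thm:eq}.

\begin{thm}\eqstatement\end{thm}

\begin{proof}
Write $d=d(a)$. We identify $\Psi_a$ with its numerator, a primitive polynomial in $L[J][Y]$. In this proof, heights of polynomials are projective heights. The notation $O_v(d)$ denotes an error depending on $v$ that vanishes for almost all~$v$, the exceptional set being independent of~$a$.

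\emph{Step 1: clearing denominators.} Choose an integer $r\geq1$ and a form $s$ of sufficiently divisible weight $rw$ on~$S'$ whose divisor is $r$ times the polar divisor of~$f$. The coefficients of $\Theta(Y)=s\cdot(Y-f)^r$ are modular forms without common zero in codimension one. The maps $p_\gamma$ are finite, so the same holds for the coefficients of
\[
 \mathcal N(Y)=\prod_{\gamma\in KaK/K}p_\gamma^*\Theta(Y).
\]
These are forms of weight $m=rwd$ on~$S$.

Fix a nonzero form $s_0$ of weight $rw$ on~$S$. Fix a nonzero $R\in L[J]$ such that $j$ induces a finite \'etale map onto $\{R\neq0\}$ from an open subset of $S$ where $s_0$ does not vanish. The ring of modular forms is finitely generated. So there is an integer $C$ such that, for every form $c$ of weight~$m$,
\[
 P_c=R^{Cd}\,N_{L(S)/L(J)}(c/s_0^d)
\]
is a polynomial of degree $O(d)$. Put $P(J,Y)=P_{\mathcal N(Y)}$. By Gauss's lemma, $P$ is the product of $\Psi_a^r$, a constant, and $O(d)$ irreducible factors of~$R$. Gelfond's inequality~\cite[Prop.~B.7.3]{HS} gives
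\begin{equation}\label{eq:P}
 h(P)=r\,h(\Psi_a)+O(d).
\end{equation}

\emph{Step 2: comparing norms.} We claim that for every nonzero form $c$ of weight $m$ over~$L_v$ (over $\C$ if $v$ is archimedean),
\begin{equation}\label{eq:norms}
 \log\abs{P_c}_v=\delta\log\sup_{S^*}\nr c_v+O_v(d),
\end{equation}
where $\abs{P_c}_v$ is the largest absolute value of a coefficient. Indeed,
\[
 \log\abs{P_c}_v=\int\log\nr c_v\,d\mu_v+O_v(d).
\]
Here $\mu_v$ has mass~$\delta$. It is the pullback by $j$ of the Gauss point if $v$ is finite, and of the Fubini--Study measure otherwise. If $v$ is archimedean, \eqref{eq:norms} follows from the compactness of normalized $\theta$-psh functions. For almost all finite~$v$, the measure $\mu_v$ is supported at the generic point of the special fiber of~$S^*$, where $\nr c_v$ attains its supremum.

At the remaining places, we use an argument of Izumi type, as in~\cite[\S6]{BFJ}. Take a regular projective model of an alteration of~$S^*$, with an ample bundle~$\mathcal A$. We choose it so that $\psi_v$ is defined on it and each point in the support of $\mu_v$ comes from a component of its special fiber $\sum b_iE_i$. Write the vertical part of $\dv(c)$ as $\sum x_ib_iE_i$. Intersecting the horizontal part with $E_i\cdot\mathcal A^{n-1}$ gives
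\[
 \sum_{l\neq i}b_l(x_l-x_i)\,(E_l\cdot E_i\cdot\mathcal A^{n-1})\leq O(m).
\]
The special fiber is connected. Starting from the smallest $x_i$ and moving to adjacent components, we find that all the $x_i$ differ by $O(m)$. This proves~\eqref{eq:norms}.

\emph{Step 3: the upper bound.} At every point of~$S$, the logarithms of the norms of the coefficients of $\mathcal N$ are at most
\[
 m\int_K(p_{ka}^*\psi_v-\psi_v)\,dk+O_v(d).
\]
For archimedean~$v$, the integral is bounded above by Section~\ref{sec:arch}. For $v\mid p$, it is at most $\log\nr{a_p^{-1}}_{V,v}+O(\log p/p)$ by~\eqref{eq:equiv} and Proposition~\ref{prop:compare}. It vanishes if $p$ is good and $a_p\in\Ga(\Z_p)$. The upper bound in~\eqref{eq:norms} only uses the integral formula, so it applies to $\mathcal N(y)$ for all $y\in\overline{L_v}$ with $\abs y_v=1$. Summing over~$v$ and using Lemma~\ref{lem:lambda}, we obtain
\[
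 h(P)\leq\delta m\bigl(\lambda(a)+O(1+\kappa(a))\bigr).
\]

\emph{Step 4: the lower bound.} Fix $y_0\in\Z$ such that $Z=\dv\Theta(y_0)$ has no component in the boundary of~$S'^*$; only finitely many values are excluded. Let $c=\mathcal N(y_0)$. Its divisor is the pullback of $Z$ by the correspondence~$T_a$, so it is proportional to $T_{a^{-1}}Z$. By Theorem~\ref{thm:main}, applied to the components of~$Z$, and Lemmas~\ref{lem:divisor} and~\ref{lem:lambda},
\[
 \frac{h(\dv c)}{\deg(\dv c)}=\lambda(a)+O(1+\kappa(a)).
\]
We have $\deg(\dv c)=m\deg S$, and the induction formula gives
\[
 h(\dv c)\leq m\,h(S)+\deg(S)\sum_vn_v\log\sup_{S^*}\nr c_v.
\]
Together with~\eqref{eq:norms}, this yields
\[
 h(P_c)\geq\delta m\bigl(\lambda(a)-O(1+\kappa(a))\bigr).
\]
Since $P_c=P(J,y_0)$, we also have $h(P_c)\leq h(P)+O(d)$. The two bounds on $h(P)$ now match, and we conclude by~\eqref{eq:P}.
\end{proof}

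\begin{proof}[Proof of Corollary~\ref{cor:eq}]
In both cases $\delta=1$ and $\kappa(a)=O(1)$. In the first, $f$ is a quotient of coprime Siegel modular forms of classical weight~$10$, and $\omega$ has classical weight~$3$. So $w=10/3$, while $\lambda(a)=3\log\ell+O(1)$ and $d(a)=\ell^3+\ell^2+\ell+1$. In the second, $\omega$ has degree $m/6$ and $f$ has a single pole. So $w=6/m$, while $\lambda(a)=\log\ell+O(1)$ and $d(a)=\ell+1$.
\end{proof}

\end{document}
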